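\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[colorlinks=true,citecolor=red,linkcolor=blue]{hyperref}
\usepackage[left=2.6cm,right=2.6cm,top=2.9cm,bottom=2.9cm]{geometry}

\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newtheorem{lemmaletter}[theoremletter]{Lemma}
\numberwithin{equation}{section}

\newcommand{\ud}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sn}{\mathbb{S}^n}
\newcommand{\uu}{\mathrm{u}}
\newcommand{\Wo}{\mathcal{W}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mod}{\mathcal{M}_{2\sigma,\Lambda}}
\DeclareMathOperator{\dist}{dist}
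\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\Capa}{Cap}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\pt}[1]{\smallskip\noindent{\bf #1}}

\title[Singular sets of complete constant $Q$-curvature metrics]{Complete metrics with constant fractional $Q$-curvature on the complement of a closed subset of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the nonempty closed sets $\Lambda\subset\Sn$, $n\ge2$, whose complement carries a complete conformal metric with constant positive $Q$-curvature of order $2\sigma$, the equation being imposed weakly across $\Lambda$. For $\frac12\le\sigma<\frac n2$ they are the sets that have at least two points and are null for an explicit Bessel capacity. This is new even for scalar curvature. For $0<\sigma<\frac12$ the capacity criterion is false, and we replace it by a criterion valid for every order. If completeness is not required, every closed set with at least two points is the singular set of a solution. The proof glues infinitely many half bubble towers in a single fixed-point argument for the dual integral equation. It needs neither a classification nor the nondegeneracy of Delaunay solutions.
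\end{abstract}

\maketitle

\begin{center}
\footnotesize
\tableofcontents
\end{center}

\section{Introduction}

The singular Yamabe problem asks which closed subsets of the round sphere $(\Sn,g_0)$ can be placed at infinite distance by a conformal metric of constant curvature. We study it for positive $Q$-curvature of any subcritical order. Throughout,
\[
n\ge2,\qquad 0<\sigma<\frac n2,\qquad \gamma:=\frac{n-2\sigma}{2},\qquad p:=\frac{n+2\sigma}{n-2\sigma}.
\]
Let $P_{2\sigma}$ be the conformally covariant operator of order $2\sigma$, which goes back to Graham, Jenne, Mason and Sparling \cite{GJMS} for integer $\sigma$ and to Graham and Zworski \cite{GZ} in general. On $\Sn$ it multiplies the spherical harmonics of degree $\ell$ by $\Gamma(\ell+\frac n2+\sigma)/\Gamma(\ell+\frac n2-\sigma)$. The metric $g=\uu^{2/\gamma}g_0$ has curvature $Q_{2\sigma}(g)=\uu^{-p}P_{2\sigma}\uu$. Prescribing the round value $Q_{n,\sigma}:=P_{2\sigma}1$ leads to
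\begin{equation}\label{eq:sphere}\tag{$\mathcal Q_{2\sigma}$}
P_{2\sigma}\uu=Q_{n,\sigma}\uu^p\quad\text{in}\quad\mathcal D'(\Sn).
\end{equation}
A \emph{solution} is a nonnegative, nonzero $\uu\in L^p(\Sn)$ satisfying \eqref{eq:sphere}. Its singular set $\sing(\uu)$ consists of the points near which it is not essentially bounded. Elsewhere it is smooth and positive. For a nonempty closed set $\Lambda\subsetneq\Sn$, we put
\[
\Mod:=\left\{g=\uu^{2/\gamma}g_0:\ \uu\text{ is a solution},\ \sing(\uu)=\Lambda,\ g\text{ is complete on }\Sn\setminus\Lambda\right\}.
\]

For $\sigma=1$, Schoen \cite{S} proved that $\Mod\neq\varnothing$ when $\Lambda$ is finite with at least two points, and Schoen and Yau \cite{SY} found the necessary condition $\dim_{\mathcal H}\Lambda\le\frac{n-2}2$. Mazzeo and Pacard \cite{MP96,MP99} treated disjoint unions of submanifolds below this dimension, and Pacard \cite{P95} treated submanifolds of exactly this dimension. For other orders, solutions that are singular along submanifolds were built in \cite{ACDFGW,CD,HS}, and restrictions on the dimension were found in \cite{GMS,MQ}. Finite sets were handled by Ao, DelaTorre, Gonz\'alez and Wei \cite{ADGW} for $\sigma<1$. The higher order case, which is our starting point, is due to Andrade, Wei and Ye.

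\begin{theoremletter}[\cite{AWY}]\label{thm:AWY}
Let $1<\sigma<\frac n2$. Every finite set with at least two points is the singular set of a solution to \eqref{eq:sphere}.
\end{theoremletter}

For sets without any regularity, the strongest existence result we know is a recent theorem of Li and Zhang on scalar curvature. It answers a question of Schoen and leaves the critical dimension open.

\begin{theoremletter}[\cite{LZ}]\label{thm:LZ}
Let $\sigma=1$ and $n\ge3$. If $\Lambda$ is closed, $\#\Lambda\ge2$ and $\dim_{\mathcal H}\Lambda<\frac{n-2}2$, then $\Mod\ne\varnothing$.
\end{theoremletter}

Our main result replaces the hypotheses of both theorems by a necessary and sufficient condition. We project stereographically from a point outside $\Lambda$ and denote the compact image of $\Lambda$ by $\Sigma\subset\R^n$. We write $\Capa_{\alpha,q}$ for the Bessel capacity associated with $\alpha$ derivatives in $L^q$; see \cite{AH}.

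\begin{maintheorem}\label{thm:capacity}
Let $\frac12\le\sigma<\frac n2$ and let $\Lambda\subsetneq\Sn$ be closed and nonempty. Then $\Mod\neq\varnothing$ if and only if $\#\Lambda\ge2$ and
\begin{equation}\label{eq:cap}
\Capa_{\alpha,q}(\Sigma)=0,\quad\text{where}\quad\alpha=\frac{n+2\sigma}{n+2-2\sigma}\quad\text{and}\quad q=\frac{n+2-2\sigma}{2}.
\end{equation}
\end{maintheorem}

For $\sigma=1$ the capacity is $\Capa_{1+2/n,n/2}$. Karakhanyan \cite{K} showed that its vanishing characterizes the domains with a complete \emph{scalar-flat} conformal metric (see also \cite{D}), and it appears in Labutin's criterion for negative scalar curvature \cite{La}. Thus, apart from the once-punctured sphere, the proper domains with a complete scalar-flat conformal metric are exactly those with one of constant positive scalar curvature; see Remark~\ref{rem:formulation}.

To cover all orders, we associate with a finite measure $\mu$ on $\R^n$, of total mass $\|\mu\|$, the Riesz and Wolff potentials
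\[
I\mu(x):=\int|x-y|^{-2\gamma}\,\ud\mu(y),\qquad\Wo\mu(x):=\int_0^\infty\left(\frac{\mu(B(x,r))}{r^\gamma}\right)^{1/\gamma}\frac{\ud r}r .
\]
Let $[\mu]$ be the least $A\in[0,\infty]$ such that $\int(I\mu_E)^p\,\ud x\le A\mu(E)$ for all Borel sets $E$, where $\mu_E$ is the restriction of $\mu$ to $E$. We call a compact set $\Sigma$ \emph{$\sigma$-thin} if there are finite measures $\mu_k$ with
\begin{equation}\label{eq:thin}
\|\mu_k\|\to0,\qquad\Wo\mu_k\ge1\ \text{ on }\Sigma,\qquad\sup_k\,[\mu_k]<\infty .
\end{equation}
The first two conditions express \eqref{eq:cap}. The third comes from the nonlinearity, and it turns out to be a real constraint exactly when $\sigma<\frac12$.

\begin{maintheorem}\label{thm:all}
Let $0<\sigma<\frac n2$ and let $\Lambda\subsetneq\Sn$ be closed with $\#\Lambda\ge2$. The following are equivalent.
\begin{itemize}
\item[{\rm(i)}] $\Mod\ne\varnothing$.
\item[{\rm(ii)}] There is a nonnegative $\uu\in L^1(\Sn)$, smooth and positive off $\Lambda$, such that $P_{2\sigma}\uu\in L^1(\Sn)$, $P_{2\sigma}\uu\ge Q_{n,\sigma}\uu^p$, and $\uu^{2/\gamma}g_0$ is complete on $\Sn\setminus\Lambda$.
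\item[{\rm(iii)}] $\Sigma$ is $\sigma$-thin.
\end{itemize}
\end{maintheorem}

In terms of Hausdorff measure we obtain the next statement. Its second part shows that the range of $\sigma$ in Theorem~\ref{thm:capacity} is optimal.

\begin{maincorollary}\label{cor:hausdorff}
Let $0<\sigma<\frac n2$ and let $\Lambda\subsetneq\Sn$ be closed with $\#\Lambda\ge2$.
\begin{itemize}
\item[{\rm(a)}] $\Mod$ is nonempty if $\dim_{\mathcal H}\Lambda<\gamma$, and empty if $\dim_{\mathcal H}\Lambda>\gamma$.
\item[{\rm(b)}] If $0<\mathcal H^\gamma(\Lambda)<\infty$, then $\Mod\ne\varnothing$ if and only if $\sigma\ge\frac12$.
\end{itemize}
\end{maincorollary}

Part (a) proves the existence assertion of \cite[Conjecture~2]{AWY}, which concerns unions of points and submanifolds. It also covers the lattice $\mathbb Z^n\cup\{\infty\}$, about which the same paper asks. We make no claim about nondegeneracy or about the analytic structure of $\Mod$. Without completeness, the size of the singular set is unrestricted.

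\begin{maintheorem}\label{thm:weak}
Let $0<\sigma<\frac n2$. A closed set $\Lambda\subset\Sn$, possibly the whole sphere, is the singular set of a solution to \eqref{eq:sphere} if and only if it is not a single point.
\end{maintheorem}

For $\sigma=1$ and certain dimensions, weak solutions with large singular sets were found by Pacard \cite{P94} and by Chen and Lin \cite{CL}.

We now describe the proof and its sources. As in \cite{AWY}, we work with the dual integral equation, and as in \cite{S,ADGW,AWY}, an end is a half tower of bubbles whose parameters solve a Toda-type system. We insert successive finite families of ends, each of which adds a fixed amount of length near $\Lambda$. This scheme, and the control of interactions by an inequality of the form $I(h^p)\le\delta h$, appear for $\sigma=1$ in \cite{LZ}. The link between completeness and Wolff potentials comes from \cite{K}.

Three points are new. First, the families in \cite{LZ} obey a packing condition with an exponent smaller than $\gamma$, which is not available in the critical dimension. Ours obey only a bound on $[\,\cdot\,]$, and the measure $u^p\,\ud x$ of every solution satisfies such a bound. This is why the necessary and the sufficient conditions meet. Second, we construct an end in a background that is merely measurable, and we keep its necksizes from drifting by means of an almost conserved flux. Third, we split the nonlinearity into a telescoping sum in which each family feels all later ones as a small bounded perturbation. One application of the Schauder--Tychonoff theorem then produces the solution. The only linear operator that we invert is the linearization at the round sphere.

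The paper is organized as follows. Section~\ref{sec:notation} fixes notation, and Section~\ref{sec:dual} contains the dual formulation and the potential theory that we quote. Section~\ref{sec:necessary} derives the obstruction to completeness. Section~\ref{sec:ends} constructs one end, and Section~\ref{sec:approx} treats finite families of ends. Section~\ref{sec:gluing} glues infinitely many families and proves the theorems. Appendix~\ref{sec:thin} compares thinness with capacity and Hausdorff measure.

\section{Notations}\label{sec:notation}

\begin{itemize}
\item We often use $\gamma p=n-\gamma$ and $\gamma(p-1)=2\sigma$.
\item $U(x):=(1+|x|^2)^{-\gamma}$ is the bubble, and $U_{x_0,\lambda}(x):=\lambda^{-\gamma}U((x-x_0)/\lambda)$.
\item $\ud x$ is Lebesgue measure, normalized so that $\int U^p\,\ud x=1$. Hence $\int U_{x_0,\lambda}^p\,\ud x=\lambda^\gamma$. We write $If:=I(f\,\ud x)$.
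\item Measures are nonnegative, balls are open, and dyadic cubes are half-open. A cube $Q$ has side $\ell(Q)$, and $\theta_Q(\mu):=\mu(Q)/\ell(Q)^\gamma$.
\item The constants $C,c>0$, and those implicit in $\lesssim$, $\simeq$ and $\mathcal O$, depend only on $n$ and $\sigma$ unless we say otherwise. The constants $C_A,c_A>0$ may also depend on $A$.
\item $\xi(y):=(2y,|y|^2-1)/(1+|y|^2)$ identifies $\R^n\cup\{\infty\}$ with $\Sn$. The measure $\ud\varsigma:=U^{p+1}\ud y$ is a multiple of the round volume, and $\|\cdot\|_r$ is the norm of $L^r(\varsigma)$.
\end{itemize}

\section{Dual representation formula}\label{sec:dual}

\subsection{The integral equation}
By the Funk--Hecke formula, the operator $G:=Q_{n,\sigma}P_{2\sigma}^{-1}$ has the classical expression (compare \cite{Lieb})
\[
G\phi=\int_{\Sn}\left(\frac2{|\xi-\xi'|}\right)^{2\gamma}\phi(\xi')\,\ud\varsigma(\xi')=U^{-1}I(U^p\phi).
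\]
Its eigenvalues decrease strictly with the degree, and the first two are $1$ and $1/p$. Therefore
\begin{equation}\label{eq:eigen}
I(U^p)=U,\qquad pI(U^p\xi)=U\xi,\qquad p\int U^p\xi\,\ud y=(0,1)\in\R^n\times\R,
\end{equation}
where the last identity is the limit of the second at infinity.

\begin{lemma}\label{lm:dual}
A function $\uu\ge0$ is a solution to \eqref{eq:sphere} if and only if $u:=U\uu$ satisfies
\begin{equation}\label{eq:dual}\tag{$\mathcal Q'_{2\sigma}$}
u=I(u^p)\quad\text{a.e. in }\R^n,\qquad0<\int U^pu\,\ud x<\infty.
\end{equation}
A solution is bounded below by a positive constant and is smooth off $\sing(\uu)$. Moreover, $\sing(\uu)$ is not a single point.
\end{lemma}

\begin{proof}
Both problems say that $\uu=G(\uu^p)$, and this identity gives $\int\uu^p\ud\varsigma=\int\uu\,\ud\varsigma=\int U^pu\,\ud x$. The kernel of $G$ is at least $1$, which gives the lower bound. Smoothness follows by the usual local bootstrap for Riesz potentials; see \cite{Li}. If $\sing(\uu)$ were one point, we could place it at infinity. By \cite{CLO,Li}, every positive locally bounded solution of $u=I(u^p)$ on $\R^n$ is some $U_{x_0,\lambda}$. Then $\uu$ would be bounded, a contradiction.
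\end{proof}

Since $\uu^{2/\gamma}g_0=4u^{2/\gamma}|\ud x|^2$, we measure the length of a curve by $\int u^{1/\gamma}\ud s$. Let $\Pi$ be the orthogonal projection of $L^2(\varsigma)$ onto the span of the components of $\xi$.

\begin{lemma}\label{lm:linear}
There are $q_0<\infty$, $\vartheta\in(0,1)$ and a linear operator $\mathscr L$, bounded on $L^1(\Sn)$ and from $L^{q_0}(\Sn)$ to $\mathcal C^{\vartheta}(\Sn)$, such that $(1-pG)\mathscr L\phi=G\phi-\frac1p\Pi\phi$.
\end{lemma}

\begin{proof}
The operator $G$ is compact on each $L^r(\Sn)$, and the kernel of $1-pG$ is the range of $\Pi$. By the Fredholm alternative, $1-pG$ is invertible on the range of $1-\Pi$. Put $\mathscr L:=G(1-pG)^{-1}(1-\Pi)$, and recall that $G$ maps $L^{q_0}$ into a H\"older space when $q_0>n/(2\sigma)$.
\end{proof}

\subsection{Potential estimates}
We use two known inequalities. In the first, both constants are comparable to the $p$-th power of the norm of $I:L^{p'}(\ud x)\to L^{p'}(\mu)$, where $p'=p/(p-1)$.

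\begin{lemmaletter}[Kerman--Sawyer \cite{KS}, Maz'ya--Verbitsky \cite{MV}]\label{lm:MV}
For a finite measure $\mu$, the least constant $A$ such that $I((I\mu)^p)\le A\,I\mu$ a.e. satisfies $A\simeq[\mu]$.
\end{lemmaletter}

\begin{lemmaletter}[Muckenhoupt--Wheeden; see {\cite[Section~3.6]{AH}}]\label{lm:MW}
Let $\mathsf M\mu(x):=\sup_{r>0}r^{-2\gamma}\mu(B(x,r))$. Then $\mathsf M\mu\le I\mu$ and $\int(I\mu)^p\ud x\lesssim\int(\mathsf M\mu)^p\ud x$.
\end{lemmaletter}

\begin{lemma}\label{lm:basic}
Let $\mu$ be a finite measure.
\begin{itemize}
\item[{\rm(a)}] For any dyadic grid, $\int(I\mu)^p\ud x\simeq\sum_Q\theta_Q(\mu)^{p-1}\mu(Q)$.
\item[{\rm(b)}] If $[\mu]\le A$, then $\mu(B(x,r))\le C_Ar^\gamma$, and $\int(I(\phi\mu))^p\ud x\le A\int\phi\,\ud\mu$ whenever $0\le\phi\le1$.
\item[{\rm(c)}] If $\mu$ is the uniform measure of mass $\rho^\gamma$ on a ball of radius $\rho$, then $[\mu]\le C$.
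\end{itemize}
\end{lemma}

\begin{proof}
We have $I\mu\gtrsim\sum_Q\ell(Q)^{-2\gamma}\mu(Q)\one_Q$ and $\mathsf M\mu\lesssim\sup_Q\ell(Q)^{-2\gamma}\mu(3Q)\one_Q$. Together with Lemma~\ref{lm:MW}, these give (a). For (b), first take $E=B(x,r)$ in the definition of $[\mu]$. Then write $\phi=\int_0^1\one_{\{\phi>t\}}\ud t$ and use Jensen's inequality. For (c), note that $\theta_Q(\mu)\lesssim\min\{(\ell(Q)/\rho)^{n-\gamma},(\rho/\ell(Q))^\gamma\}$. Hence $\sum_{Q\ni x}\theta_Q(\mu)^{p-1}\le C$, and we apply (a) to $\mu_E$.
\end{proof}

\section{The obstruction to completeness}\label{sec:necessary}

The following fact is the source of all our necessary conditions. For $\sigma=1$, compare \cite{K,MQ}.

\begin{proposition}\label{prop:necessary}
Let $\Sigma\subset\R^n$ be compact, let $\mu$ be a finite measure, and let $u=I\mu$. Suppose that $\int u^{1/\gamma}\ud s=\infty$ along every curve in $\R^n\setminus\Sigma$ that tends to a point of $\Sigma$. Then $\Wo\mu=I\mu=\infty$ on $\Sigma$. In particular, $\Sigma$ has measure zero and $u(x)\to\infty$ as $\dist(x,\Sigma)\to0$.
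\end{proposition}

\begin{proof}
Suppose that $0\in\Sigma$ and $\Wo\mu(0)<\infty$. For $j\in\mathbb Z$, let
\[
B_j:=B(0,2^{-j}),\qquad\theta_j:=2^{j\gamma}\mu(B_j),\qquad\Theta_j:=\sum_{i\le j}2^{-(j-i)\gamma}\theta_i .
\]
Then $\sum\theta_j^{1/\gamma}<\infty$, and hence $\sum\Theta_j^{1/\gamma}<\infty$. Let $L(y,y')$ be the integral of $u^{1/\gamma}$ over the segment $[y,y']$.

\pt{Claim:} The mean value of $L^\gamma$ over $B_j\times B_{j+1}$ is at most $C_0\Theta_j$.

By scaling we may take $j=0$. Put $r=\max\{1,1/\gamma\}$. The inequalities of H\"older and Minkowski give
\[
L(y,y')^\gamma\lesssim\int\big\||\cdot-x|^{-2\gamma}\big\|_{L^r([y,y'])}\,\ud\mu(x).
\]
It suffices to bound the mean value of the norm by $C(1+|x|)^{-2\gamma}$. This is clear for $|x|\ge2$, so let $|x|<2$. If $\gamma\ge1$, it follows from Fubini's theorem, because $(1-t)y+ty'$ has bounded density, uniformly in $t\in[0,1]$. If $\gamma<1$, the norm is at most $Cd^{-\gamma}$, where $d$ is the distance from $x$ to the line through $y$ and $y'$. For fixed $y$, the proportion of $y'$ with $d<\epsilon$ is $\mathcal O(\epsilon/|y-x|)$. Since $n\ge2$, the proportion of such pairs is $\mathcal O(\epsilon)$. Thus $d^{-\gamma}$ has bounded mean value, and the claim follows.

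\smallskip
Call $y\in B_j$ good if the mean value of $L(y,\cdot)^\gamma$ over $B_{j+1}$ is at most $4C_0\Theta_j$. Good points fill at least three quarters of $B_j$. If $y$ is good, then $L(y,y')^\gamma\le16C_0\Theta_j$ on at least three quarters of $B_{j+1}$, and so at some good $y'\in B_{j+1}$. Starting from a good point outside $\Sigma$ in a large ball $B_{j_0}$, we obtain a polygonal curve of finite length that tends to $0$. Stopping it when it first meets $\Sigma$ contradicts the hypothesis.

So $\Wo\mu=\infty$ on $\Sigma$. If $I\mu(x)<\infty$, then $\mu(B(x,r))\le I\mu(x)r^{2\gamma}$, and $\Wo\mu(x)<\infty$. Hence $I\mu=\infty$ on $\Sigma$. The last assertions hold because $I\mu$ is locally integrable and lower semicontinuous.
\end{proof}

\section{Delaunay-type ends}\label{sec:ends}

This section shows that a unit point mass, placed in a small and nearly constant positive background, can be replaced by a complete end.

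\subsection{An almost conserved flux}
We use the Emden--Fowler coordinates $x=e^{-t}\theta$ and $X=(t,\theta)\in\R\times\mathbb S^{n-1}$, with $\ud x=e^{-nt}\ud X$. If $v=|x|^\gamma w$, then $|x|^\gamma I(w^p)=\mathcal K(v^p)$, where $\mathcal K$ has the kernel
\[
k(X,X')=\big(2\cosh(t-t')-2\theta\cdot\theta'\big)^{-\gamma}.
\]
The integral of $k$ in $\theta'$ is an integrable function of $t-t'$, and $k\simeq e^{-\gamma|t-t'|}$ for $|t-t'|\ge1$. Moreover,
\begin{equation}\label{eq:kt}
|\partial_tk|\le\gamma\coth(|t-t'|/2)\,k .
\end{equation}
For bounded $v\ge0$ and a Lipschitz function $\chi(t)$ with compactly supported derivative, set
\[
\mathcal P(v,\chi):=\frac12\iint\partial_tk\,\big(\chi(t)-\chi(t')\big)v(X)^pv(X')^p\,\ud X\ud X'+\frac1{p+1}\int\dot\chi\,v^{p+1}\ud X .
\]
By \eqref{eq:kt} the integrals converge absolutely, and $\mathcal P(\cdot,\chi)$ is Lipschitz on bounded sets for the supremum norm. Let $\chi_m(t):=\min\{1,\max\{0,t-m\}\}$. For exact solutions, $\mathcal P(v,\chi_m)$ is a Pohozaev invariant; its radial form is the conserved energy in \cite[Section~2]{ADKRWY}. We need a stable version of the conservation law that involves no derivative of the error.

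\begin{lemma}\label{lm:flux}
Let $v$ be continuous with $0\le v\le C_0$, and let $\mathscr E:=v-\mathcal K(v^p)$. If $|m-m'|\le1$, then
\[
|\mathcal P(v,\chi_m)-\mathcal P(v,\chi_{m'})|\le C\sup_{|t-m|\le6}|\mathscr E|,
\]
where $C$ depends only on $n$, $\sigma$ and $C_0$.
\end{lemma}

\begin{proof}
Take $m=0$ and $\chi:=\chi_0-\chi_{m'}$, which is supported in $[-2,2]$. Let $\epsilon>0$ be an upper bound for $|\mathscr E|$ on $\{|t|\le6\}$. Since $\mathcal P$ is bounded, we may assume that $\epsilon\le1$. Put
\[
\Omega(r):=\sup\{|v(t+h,\theta)-v(t,\theta)|:\ |t|\le r,\ 0\le h\le\epsilon,\ \theta\in\mathbb S^{n-1}\}.
\]

\pt{Step 1:} $\Omega(4)\le C\epsilon$.

With a smooth cutoff in $t-t'$, split $k$ into a part supported in $\{|t-t'|\le\rho\}$ and a part supported in $\{|t-t'|\ge\rho/2\}$. The integral of the first part tends to $0$ with $\rho$. By \eqref{eq:kt}, the $t$-derivative of the second part has $L^1$ norm $\mathcal O(1/\rho)$. Since $v=\mathcal K(v^p)+\mathscr E$, there is $\rho_0\le\frac12$ such that
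\[
\Omega(r)\le\tfrac14\Omega(r+\rho)+C\epsilon/\rho\qquad\text{for }0<\rho\le\rho_0\text{ and }r+\rho\le5 .
\]
Iterating with $\rho=2^{-i}\rho_0$, $i\ge0$, proves the step, because $\Omega\le C_0$.

\pt{Step 2:} $|\mathcal P(v,\chi)|\le C\epsilon$.

Let $\tilde v(t,\theta):=\epsilon^{-1}\int_0^\epsilon v(t+h,\theta)\ud h$ for $|t|<3$, and $\tilde v:=v$ elsewhere. By Step 1, $|\tilde v-v|\le C\epsilon$ everywhere and $|\partial_t\tilde v|\le C$ for $|t|<3$. In particular, $|\tilde v-\mathcal K(\tilde v^p)|\le C\epsilon$ for $|t|\le2$. Integration by parts and the antisymmetry of $\partial_tk$ give
\[
\mathcal P(\tilde v,\chi)=\int\partial_t(\chi\tilde v^p)\big(\tilde v-\mathcal K(\tilde v^p)\big)\ud X .
\]
(To justify this, add a positive constant inside the bracket defining $k$, and let it tend to zero using \eqref{eq:kt}.) Hence $|\mathcal P(\tilde v,\chi)|\le C\epsilon$. Since $|\mathcal P(v,\chi)-\mathcal P(\tilde v,\chi)|\le C\epsilon$, the lemma follows.
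\end{proof}

\subsection{Half bubble towers}
We shall fix a small $\eta>0$, and then a much smaller $\beta_0>0$, both depending only on $n$ and $\sigma$. In the rest of this section, implicit constants do not depend on $\eta$. The symbol $\mathrm o(1)$ refers to $\beta\to0$ with $\eta$ fixed, uniformly in all other data.

Let $\mathcal Z$ be the set of sequences $z=(a_j,\tau_j,\psi_j)_{j\ge0}$ with
\[
a_j\in\R^n,\quad|a_j|\le\eta,\qquad\tfrac12\le\tau_j\le2,\qquad\|\psi_j\|_{\mathcal C^\vartheta(\Sn)}\le\eta^3 .
\]
We give it the product topology, using the supremum norm for $\psi_j$. It is compact, convex and metrizable. For $0<\beta\le\beta_0$ and $z\in\mathcal Z$, put $\tau_{-1}:=1$, $\lambda_0:=1$ and $\lambda_{j+1}^\gamma:=\beta\tau_j\lambda_j^\gamma$. Define
\[
U_j:=U_{\lambda_ja_j,\lambda_j},\qquad w_j(x):=U_j(x)\big(1+\psi_j(x/\lambda_j-a_j)\big),\qquad w=w_{\beta,z}:=\sum_{j\ge0}w_j .
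\]
Fix a continuous $\zeta:[0,\infty)\to[0,1]$ that equals $1$ on $[0,\frac12]$ and vanishes on $[1,\infty)$. The share of the nonlinearity that we assign to an end $w>0$ in a background $b\ge0$ is
\[
F(b,w):=\zeta(b/w)\big((b+w)^p-b^p\big).
\]
This function is homogeneous of degree $p$, and
\begin{equation}\label{eq:F}
|F(b,w)-w^p|\lesssim w^{p-1}\min\{b,w\}.
\end{equation}

\begin{definition}\label{def:compatible}
A number $\beta\in(0,\beta_0]$ and a measurable function $b\ge0$ on $\R^n$ are compatible if
\[
b\le2\beta\ \text{ on }B(0,1)\qquad\text{and}\qquad\int U^p|b-\beta|\,\ud x\le\eta^2\beta .
\]
The set $\mathcal B$ of compatible pairs carries the topology of $\R\times L^1_{\rm loc}(\R^n)$.
\end{definition}

\begin{proposition}\label{prop:end}
For suitable $\eta$ and $\beta_0$, the following holds.
\begin{itemize}
\item[{\rm(a)}] The function $w=w_{\beta,z}$ is continuous on $\R^n\setminus\{0\}$, and it depends continuously on $(\beta,z)$ for locally uniform convergence. It satisfies $U\lesssim w\lesssim|x|^{-2\gamma}$ and
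\[
\big||x|^{2\gamma}w-1\big|\le\tfrac14\eta^2\ \text{ for }|x|\ge\eta^{-2},\qquad\beta^{1/2}\lesssim|x|^\gamma w\lesssim1\ \text{ for }|x|\le1 .
\]
\item[{\rm(b)}] There is a continuous map $\mathscr T:\mathcal B\times\mathcal Z\to\mathcal Z$ such that $\mathscr T(\beta,b,z)=z$ implies
\[
w_{\beta,z}=I\big(F(b,w_{\beta,z})\big)\quad\text{in}\quad\R^n\setminus\{0\}.
\]
\end{itemize}
\end{proposition}

Put $s_j:=-\log\lambda_j$, $t_j:=\frac12(s_j+s_{j+1})$ and $t_{-1}:=-\infty$. Then
\begin{equation}\label{eq:profile}
|x|^\gamma w_j\simeq|x|^\gamma U_j\simeq e^{-\gamma|t-s_j|},\qquad e^{-\gamma(s_{j+1}-s_j)}=\beta\tau_j .
\end{equation}
Part (a) follows from \eqref{eq:profile} and from $|x|^{2\gamma}w_0=1+\mathcal O(\eta^3)$ for $|x|\ge\eta^{-2}$. We prove (b) in the next two subsections.

\subsection{Projections on the approximate kernels}
Let $A_j:=\{t_{j-1}\le t<t_j\}$ be the region where the $j$-th bubble dominates. Define
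\[
\omega_j:=\frac{\one_{A_j}F(b,w)-w_j^p}{U_j^p},\qquad h_j:=\frac{b+w-w_j}{U_j}.
\]
We regard both as functions of $y=x/\lambda_j-a_j$, and thus as functions on $\Sn$.

\begin{lemma}\label{lm:projection}
For $(\beta,b)\in\mathcal B$, $z\in\mathcal Z$ and $j\ge0$, we have $\|\omega_j\|_\infty\lesssim1$, $\|\omega_j\|_1\lesssim\beta$ and
\[
\beta^{-1}\int\omega_j\,\xi\,\ud\varsigma=(-2\tau_ja_j,\ \tau_{j-1}-\tau_j)+\mathcal O(\eta^2).
\]
\end{lemma}

\begin{proof}
Let $h_j^0(y):=\beta\big(\tau_{j-1}+\tau_j|y+a_j|^{-2\gamma}\big)/U(y)$. By \eqref{eq:eigen}, $\|h_j^0\|_1\le4\beta$.

\pt{Claim 1:} $\|h_j-h_j^0\|_1\lesssim\eta^2\beta$.

We must estimate $Uh_j=\lambda_j^\gamma(b+\sum_{i\ne j}w_i)$ in $L^1(U^p\ud y)$. With $\ell_j:=\lambda_{j+1}/\lambda_j=\mathrm o(1)$, the neighbouring bubbles contribute
\begin{align*}
\lambda_j^\gamma w_{j+1}&=\beta\tau_j(1+\mathcal O(\eta^3))\big(\ell_j^2+|y+a_j-\ell_ja_{j+1}|^2\big)^{-\gamma},\\
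\lambda_j^\gamma w_{j-1}&=\beta\tau_{j-1}(1+\mathcal O(\eta^3))\,U\big(\ell_{j-1}(y+a_j)-a_{j-1}\big)\qquad(j\ge1).
\end{align*}
Note that $U(a_{j-1})=1+\mathcal O(\eta^2)$. By dominated convergence, these functions differ in $L^1(U^p\ud y)$ from $\beta\tau_j|y+a_j|^{-2\gamma}$ and $\beta\tau_{j-1}$, respectively, by $(\mathcal O(\eta^2)+\mathrm o(1))\beta$. The bubbles with $|i-j|\ge2$ add up to $\mathcal O(\beta^2)(1+|y+a_j|^{-2\gamma})$. For $j\ge1$, the background contributes
\[
\int U_j^pb\,\ud x\le2\beta\lambda_j^\gamma+C\lambda_j^{n-\gamma}\int_{|x|\ge1}U^pb\,\ud x\lesssim\beta^2 .
\]
For $j=0$ it takes the place of the missing bubble $w_{-1}$, since $\int U_0^p|b-\beta\tau_{-1}|\ud x\lesssim\eta^2\beta$. This proves the claim.

\pt{Claim 2:} $|\omega_j|\lesssim1$ and $|\omega_j-ph_j|\lesssim\eta^3h_j+\varphi(h_j)$, where $\varphi(h):=\min\{h,h^{\min\{p,2\}}\}$.

By \eqref{eq:profile}, $w\lesssim U_j$ on $A_j$ and $h_j\gtrsim1$ off $A_j$. Together with \eqref{eq:F}, this gives the first bound. It also gives the second one wherever $h_j\ge c$. Where $h_j<c$ with $c$ small, we are in $A_j$ and $\zeta(b/w)=1$. There $\omega_j=(1+\psi_j+h_j)^p-(1+\psi_j)^p+\mathcal O(h_j^p)$, and Taylor's formula proves the claim.

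\smallskip
The function $\varphi$ is Lipschitz, and $\|\varphi(h_j^0)\|_1=\mathrm o(\beta)$ because $h_j^0/\beta$ is bounded in $L^r(\varsigma)$ for some $r>1$. The two claims thus yield $\|\omega_j-ph_j^0\|_1\lesssim\eta^2\beta$. Finally, \eqref{eq:eigen} gives
\[
\frac p\beta\int h_j^0\,\xi\,\ud\varsigma=\tau_{j-1}(0,1)+\tau_jU(a_j)\xi(-a_j)=(-2\tau_ja_j,\tau_{j-1}-\tau_j)+\mathcal O(\eta^2).\qedhere
\]
\end{proof}

\subsection{The Toda-type system}

\begin{proof}[Proof of Proposition~\ref{prop:end}{\rm(b)}]
Set
\[
\phi_j:=\omega_j+(1+\psi_j)^p-1-p\psi_j,\qquad c_j=(c_j',c_j''):=\beta^{-1}\int\phi_j\,\xi\,\ud\varsigma\in\R^n\times\R .
\]
The map $\mathscr T$ replaces $\psi_j$ by $\mathscr L\phi_j$, and it replaces $(a_j,\tau_j)$ by the point of $\overline{B}(0,\eta)\times[\frac12,2]$ nearest to $(a_j,\tau_j)+c_j$. By Lemmas~\ref{lm:linear} and \ref{lm:projection},
\[
\|\mathscr L\phi_j\|_{\mathcal C^\vartheta}\le C(\beta^{1/q_0}+\eta^6)\le\eta^3,
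\]
so $\mathscr T$ takes values in $\mathcal Z$. Along a convergent sequence in $\mathcal B\times\mathcal Z$, each $\phi_j$ stays bounded and converges in measure. Hence $\mathscr T$ is continuous.

Let $z$ be a fixed point. Lemma~\ref{lm:linear} gives $1+\psi_j=G((1+\psi_j)^p+\omega_j)-\frac1p\Pi\phi_j$. Multiplying by $U_j$ and summing, we get
\begin{equation}\label{eq:projected}
w=I(F(b,w))-\frac1p\sum_{j\ge0}U_j\,\Pi\phi_j,\qquad|\Pi\phi_j|\lesssim\beta|c_j| .
\end{equation}
We have to show that every $c_j$ vanishes. Since $\mathscr L$ is bounded on $L^1$, we have $\|\psi_j\|_1\lesssim\beta+\eta^3\|\psi_j\|_1$. Thus $\|\psi_j\|_1\lesssim\beta$ and $\|\phi_j-\omega_j\|_1\lesssim\eta^3\beta$. By Lemma~\ref{lm:projection},
\begin{equation}\label{eq:toda}
c_j'=-2\tau_ja_j+\mathcal O(\eta^2),\qquad c_j''=\tau_{j-1}-\tau_j+\mathcal O(\eta^2).
\end{equation}

\pt{Claim 1:} $c_j'=0$ for all $j$. If $|\tau_{j-1}-1|\le\frac14$, then also $c_j''=0$.

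At a fixed point, $c_j$ lies in the outer normal cone of $\overline B(0,\eta)\times[\frac12,2]$ at $(a_j,\tau_j)$. If $|a_j|=\eta$, then $c_j'\cdot a_j\le-\eta^2+C\eta^3<0$, which is impossible. So $|a_j|<\eta$ and $c_j'=0$. Now let $|\tau_{j-1}-1|\le\frac14$. Then $\tau_j=2$ would give $c_j''<0$, and $\tau_j=\frac12$ would give $c_j''>0$. Both are impossible, so $c_j''=0$.

\smallskip
The errors in \eqref{eq:toda} could add up along the tower. We rule this out with the flux of $v:=|x|^\gamma w$, which is bounded by \eqref{eq:profile}.

\pt{Claim 2:} $\mathcal P(v,\chi_{t_j})=-\gamma\beta\big(\tau_j+\mathcal O(\eta^2)\big)$ for all $j\ge0$.

By symmetry, the first term of $\mathcal P$ is the integral over $\{t>t'\}$ without the factor $\frac12$. Only pairs with $t>t_j$ and $t'<t_j+1$ contribute. Within a bounded distance of $t_j$ we have $v\lesssim\beta^{1/2}$. So the second term of $\mathcal P$ and the pairs with $t-t'\le1$ contribute $\mathcal O(\beta^{(p+1)/2})=\mathrm o(\beta)$. For the other pairs, $|\partial_tk|\lesssim e^{-\gamma t}e^{\gamma t'}$. Let $T:=\frac1{4\gamma}\log\frac1\beta$. From \eqref{eq:profile} and $p>1$,
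\[
\int_{t>t_j,\ |t-s_{j+1}|>T}e^{-\gamma t}v^p\ud X=\mathrm o(\lambda_{j+1}^\gamma),\qquad\int_{t<t_j+1,\ |t-s_j|>T}e^{\gamma t}v^p\ud X=\mathrm o(\lambda_j^{-\gamma}).
\]
On the window $\{|t-s_i|\le T\}$ we have $w=(1+\mathcal O(\eta^3)+\mathrm o(1))U_i$. Also $e^{-\gamma t}v^p\ud X=w^p\ud x$ and $e^{\gamma t}v^p\ud X=|x|^{-2\gamma}w^p\ud x$. Since $\int U_{j+1}^p\ud x=\lambda_{j+1}^\gamma$ and $I(U_j^p)(0)=\lambda_j^{-\gamma}U(a_j)$, we get
\[
\int_{|t-s_{j+1}|\le T}e^{-\gamma t}v^p\ud X=(1+\mathcal O(\eta^2))\lambda_{j+1}^\gamma,\qquad\int_{|t-s_j|\le T}e^{\gamma t}v^p\ud X=(1+\mathcal O(\eta^2))\lambda_j^{-\gamma}.
\]
When $t$ lies in the first window and $t'$ in the second, $\chi_{t_j}(t)-\chi_{t_j}(t')=1$ and $\partial_tk=-(\gamma+\mathrm o(1))e^{-\gamma(t-t')}$. The claim follows, because $(\lambda_{j+1}/\lambda_j)^\gamma=\beta\tau_j$.

\pt{Claim 3:} If $c_0=\dots=c_J=0$, then $\tau_J=1+\mathcal O(\eta^2)$, uniformly in $J$.

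For $J=0$ this is \eqref{eq:toda}. In general, we estimate $\mathscr E=|x|^\gamma(w-I(w^p))$ for $1\le t\le s_{J+1}$, using \eqref{eq:projected} and \eqref{eq:F}. On $B(0,1)$ we have $|x|^{n-\gamma}|F(b,w)-w^p|\lesssim\beta e^{-\gamma t}$, and this region contributes $\mathcal O(\beta te^{-\gamma t})$ after applying $\mathcal K$. The complement of $B(0,1)$ contributes at most $Ce^{-\gamma t}\int U^pb\,\ud x\lesssim\beta e^{-\gamma t}$. The sum in \eqref{eq:projected} runs only over $j>J$, and $|c_j|\lesssim1$. Altogether,
\[
|\mathscr E|\lesssim\beta\big(e^{-\gamma t/2}+e^{-\gamma(s_{J+1}-t)}\big)\qquad\text{for }1\le t\le s_{J+1}.
\]
We pass from $t_0$ to $t_J$ in unit steps, the last one possibly shorter, and apply Lemma~\ref{lm:flux} at each step. Since $e^{-\gamma t_0}\simeq e^{-\gamma(s_{J+1}-t_J)}\simeq\beta^{1/2}$, the two geometric series give
\[
|\mathcal P(v,\chi_{t_J})-\mathcal P(v,\chi_{t_0})|\lesssim\beta^{5/4}.
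\]
By Claim 2, $\tau_J=\tau_0+\mathcal O(\eta^2)$, which proves Claim 3.

\smallskip
Since $\tau_{-1}=1$, Claims 1 and 3 show by induction that $c_j=0$ for all $j$, provided that $\eta$ is small.
\end{proof}

From now on $\eta$ and $\beta_0$ are fixed.

\section{Approximate solution}\label{sec:approx}

\subsection{Packings}
We first decide where the ends are placed and how large they are.

\begin{definition}
A packing centered on a set $K$ is a nonempty finite family of balls $B_e=B(x_e,\rho_e)$ with $x_e\in K$, such that the balls $B(x_e,2\rho_e)$ are pairwise disjoint. We identify it with the measure $\nu=\sum_e\nu_e$, where $\nu_e$ is the uniform measure of mass $\rho_e^\gamma$ on $B_e$.
\end{definition}

\begin{lemma}\label{lm:packing}
Let $K\neq\varnothing$ be compact, and let $\mu$ be a finite measure with $[\mu]\le A$ and $\Wo\mu\ge1$ on $K$. Then there is a packing $\nu$ centered on $K$ such that
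\[
\|\nu\|\le\|\mu\|,\qquad\Wo\nu\ge c_A\ \text{ on }K,\qquad[\nu]\le C_A .
\]
\end{lemma}

\begin{proof}
By lower semicontinuity and compactness, there is $J$ such that
\begin{equation}\label{eq:truncated}
\int_{2^{-J}}^\infty\mu(B(x,r))^{1/\gamma}r^{-2}\ud r>\tfrac12\quad\text{for all}\quad x\in K.
\end{equation}
Choose nested sets $\dots\subset N_{J-1}\subset N_J\subset K$, where $N_j$ is a maximal $2^{-j}$-separated subset of $K$. For $y\in\R^n$, take the largest $j\le J$ with $\dist(y,K)\le2^{-j}$, and let $\pi(y)$ be a point of $N_j$ nearest to $y$, ties being broken by a fixed order. Then
\begin{equation}\label{eq:move}
|y-\pi(y)|\le2^{1-j}\le4\max\{\dist(y,K),2^{-J}\}.
\end{equation}
For $a\in N_J$, put
\[
D_a:=\pi^{-1}(a),\qquad\rho_a:=\mu(D_a)^{1/\gamma},\qquad\ell_a:=\sup\{2^{-j}:a\in N_j\}\in(0,\infty].
\]
We have $D_a\subset\overline B(a,2\ell_a)$, so $\rho_a\le C_A\ell_a$ by Lemma~\ref{lm:basic}(b). For every $r>0$, the points with $\ell_a>r$ are $r$-separated.

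Go through the points with $\rho_a>0$ in order of decreasing $\rho_a$. Keep $a$ if $B(a,2\rho_a)$ is disjoint from the corresponding balls of the points already kept. The kept points $x_e$, with their radii $\rho_e$ and sets $D_e$, define a packing $\nu$ with $\|\nu\|\le\|\mu\|$. Each $a$ with $\rho_a>0$ can be assigned to some $e$ with $\rho_a\le\rho_e$ and $|a-x_e|<4\rho_e$. Among the points assigned to $e$, those with $\ell_a\le\rho_e$ have $D_a\subset B(x_e,6\rho_e)$, and there are at most $C$ others. Therefore
\begin{equation}\label{eq:assigned}
\sum_{a\text{ assigned to }e}\mu(D_a)\le C_A\rho_e^\gamma .
\end{equation}

\pt{Claim 1:} $\Wo\nu(x)\ge c_A$ for $x\in K$.

If $|x-x_e|\le8\rho_e$ for some $e$, then $\Wo\nu(x)\ge\int_{9\rho_e}^\infty\rho_er^{-2}\ud r=\frac19$. Suppose not, and let $r\ge2^{-J}$. By \eqref{eq:move}, $\pi$ maps $B(x,r)$ into $B(x,5r)$. If $a\in B(x,5r)$ is assigned to $e$, then $|x-x_e|<5r+\frac12|x-x_e|$, and so $B_e\subset B(x,12r)$. Now \eqref{eq:assigned} gives $\mu(B(x,r))\le C_A\nu(B(x,12r))$, and the claim follows from \eqref{eq:truncated}.

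\pt{Claim 2:} $[\nu]\le C_A$.

Given a Borel set $E$, let $\tilde\mu:=\sum_e\rho_e^{-\gamma}\nu_e(E)\mu_{D_e}$, which has mass $\nu(E)$. Consider the balls $B_e$ that meet a given ball $B(y,r)$. Those with $\ell_{x_e}\le r$ have $D_e\subset B(y,C_Ar)$. At most $C$ of them have $\rho_e\le r<\ell_{x_e}$. At most one has $\rho_e>r$, since in that case $y\in B(x_e,2\rho_e)$. It follows that
\[
\mathsf M\nu_E\le C_A\mathsf M\tilde\mu+C\max_e\mathsf M\big((\nu_e)_E\big).
\]
By Lemma~\ref{lm:MW} and Lemma~\ref{lm:basic}(b),(c),
\[
\int(I\nu_E)^p\ud x\le C_A\int(I\tilde\mu)^p\ud x+C\sum_e\int\big(I(\nu_e)_E\big)^p\ud x\le C_A\nu(E).\qedhere
\]
\end{proof}

\subsection{Interaction estimates}
Let $\nu$ be a packing and let $R\ge1$. The end at $x_e$ will have scale $\lambda_e:=\rho_e/R$ and mass $m_e:=\lambda_e^\gamma$. We write
\[
Y_e:=m_e|x-x_e|^{-2\gamma},\qquad Y:=\sum_eY_e,\qquad Y_e':=\sum_{e'\ne e}Y_{e'},\qquad M:=R^{-\gamma}\min_eI(\nu-\nu_e).
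\]
At each point, the bounded function $M$ measures the influence of all the ends except the dominant one.

\begin{lemma}\label{lm:interaction}
If $[\nu]\le A$, then, with constants independent of $R$,
\[
M\lesssim\min_eY_e'\le C_AM,\qquad m_eY_e'(x_e)\le C_AR^{-2\gamma},\qquad I(M^p)\le C_AR^{-2\sigma}M .
\]
\end{lemma}

\begin{proof}
We have $R^{-\gamma}I\nu_e\simeq m_e(\rho_e+|x-x_e|)^{-2\gamma}$. This is $\lesssim Y_e$ everywhere and $\simeq Y_e$ off $B_e$. So the first inequality holds everywhere, and the second holds off $\bigcup B_e$. On $B_e$, the disjointness of the doubled balls and Lemma~\ref{lm:basic}(b) give
\[
Y_e'\simeq R^{-\gamma}I(\nu-\nu_e)\le C_AR^{-\gamma}\rho_e^{-\gamma}\le C_AR^{-\gamma}I\nu_e .
\]
Since $I\nu_e\le I(\nu-\nu_{e'})$ for $e'\ne e$, this proves the second inequality on $B_e$. It also proves the third. Finally, $[\nu-\nu_e]\le A$, so Lemma~\ref{lm:MV} gives $I(M^p)\le C_AR^{-\gamma p}I(\nu-\nu_e)$ for every $e$. This holds everywhere by continuity, and we take the minimum over $e$.
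\end{proof}

\subsection{A finite family of ends}
The construction uses constants $C_1$, $\delta$ and $R$, which will depend only on $A$. The first family is placed in an almost empty space, and each later one on top of its predecessors. Accordingly, we distinguish two settings.

\begin{definition}\label{def:setting}
A background for a packing $\nu$ consists of a measurable function $b$ on $\R^n$ and numbers $\bar b_e$, of one of the following types.
\begin{itemize}
\item[{\rm(I)}] The packing has two balls, $0\le b\le\delta M$, and $\bar b_e=0$. In this case we put
\[
V:=\R^n,\qquad b_\pm:=0,\qquad D(b,W):=(b+W)^p .
\]
\item[{\rm(II)}] We are given a bounded open set $V$ and numbers $r_*>0$ and $0<b_-\le b_+$, such that $B(x_e,r_*)\subset V$ for all $e$ and
\begin{equation}\label{eq:smallV}
b_+^pb_-^{-1}\sup I\one_V\le R^{-2\sigma}.
\end{equation}
The function $b$ and the numbers $\bar b_e$ take values in $[b_-,b_+]$, and $|b-\bar b_e|\le\delta b_-$ on $B(x_e,r_*)$. In this case we put
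\[
D(b,W):=\one_V\big((b+W)^p-b^p\big).
\]
\end{itemize}
\end{definition}

We aim to solve $W=I(D(b,W))$. The unknown is a sum of ends and of the potential of a bounded density. Let
\[
\Phi:=C_1\big(M^p+\one_Vb_+^{p-1}\min\{Y,b_+\}\big)\in L^1\cap L^\infty,\qquad\mathcal F:=\{f:0\le f\le\Phi\}.
\]
With the weak topology of $L^2$, the set $\mathcal F$ is compact, convex and metrizable. The map $f\mapsto If$ is continuous from $\mathcal F$ into $\mathcal C(\R^n)$ for locally uniform convergence. For $f\in\mathcal F$ and $z_e\in\mathcal Z$, define
\begin{gather*}
\bar h_e:=\bar b_e+Y_e'(x_e),\qquad\beta_e:=m_e\bar h_e,\qquad w_e(x):=m_e^{-1}w_{\beta_e,z_e}\Big(\frac{x-x_e}{\lambda_e}\Big),\\
W:=If+\sum_ew_e,\qquad b_e:=b+W-w_e,\qquad\hat b_e(y):=m_eb_e(x_e+\lambda_ey).
\end{gather*}
Observe that $W$ depends on the background only through the numbers $\bar b_e$.

\begin{proposition}\label{prop:cluster}
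Given $A$, one can fix $C_1$, $\delta$ and $R$ so that the following holds. Let $[\nu]\le A$. In case {\rm(II)}, let $\|\nu\|$ be smaller than a constant that depends only on $A$, $b_\pm$ and $r_*$. Then, for every background, every $f\in\mathcal F$ and all $z_e\in\mathcal Z$:
\begin{itemize}
\item[{\rm(a)}] $0<\beta_e\le\beta_0$, so that $w_e$ is defined, and $c_AI\nu\le W\lesssim Y$;
\item[{\rm(b)}] the function $f^*:=D(b,W)-\sum_eF(b_e,w_e)$ belongs to $\mathcal F$;
\item[{\rm(c)}] $(\beta_e,\hat b_e)\in\mathcal B$ for every $e$.
\end{itemize}
If moreover $f^*=f$ and $\mathscr T(\beta_e,\hat b_e,z_e)=z_e$ for all $e$, then $W=I(D(b,W))$ away from the centers.
\end{proposition}

\begin{proof}
We choose $C_1$ in Step 2 and $\delta\le\frac12$ in Step 3, both independently of $R$. Then we take $R$ large.

\pt{Step 1:} Proof of (a).

The triangle inequality gives
\[
|x-y|^{-2\gamma}|y-x_e|^{-2\gamma}\lesssim|x-x_e|^{-2\gamma}\big(|x-y|^{-2\gamma}+|y-x_e|^{-2\gamma}\big).
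\]
In case (II), this yields $I(\one_VY)\lesssim Y\sup I\one_V$. By Lemma~\ref{lm:interaction} and \eqref{eq:smallV}, in both cases and for large $R$,
\begin{equation}\label{eq:diffuse}
If\le I\Phi\le C_1C_AR^{-2\sigma}\big(M+\min\{Y,b_-\}\big)\le\delta\big(M+\min\{Y,b_-\}\big).
\end{equation}
Next, $0<\beta_e\le\|\nu\|b_++C_AR^{-2\gamma}\le\beta_0$. Proposition~\ref{prop:end}(a) gives $R^{-\gamma}I\nu_e\lesssim w_e\lesssim Y_e$, and (a) follows.

\pt{Step 2:} Proof of (b).

The term $F(b_e,w_e)$ vanishes unless $w_e>b_e$, so at each point at most one such term is nonzero. Off $V$ all of them vanish, since there $w_e\le C\|\nu\|r_*^{-2\gamma}\le b_-$. Also $F(b_e,w_e)\le(b+W)^p-b_e^p$ and $b_e\ge b$. Hence $f^*\ge0$, and $f^*=0$ off $V$.

At a point of $V$, choose $e$ for which $w_e$ is largest, and put $h:=W-w_e$, so that $b_e=b+h$. By \eqref{eq:diffuse} and Lemma~\ref{lm:interaction},
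\begin{equation}\label{eq:h}
h\le If+C\min_{e'}Y_{e'}'\le C_AM+\tfrac12b_- .
\end{equation}
If $w_e\ge2b_e$, then $f^*=D(b,h)$. Otherwise $W\le3(b+h)$. In either case,
\[
f^*\le D\big(b,\min\{W,3(b+h)\}\big).
\]
In case (I) this is at most $C(b+h)^p\le C_AM^p$. In case (II) with $h>b$, \eqref{eq:h} gives $h\le2C_AM$, and $f^*\lesssim h^p\le C_AM^p$. In case (II) with $h\le b$, we get $f^*\lesssim b^{p-1}\min\{W,b\}\lesssim b_+^{p-1}\min\{Y,b_+\}$. None of these constants depends on $C_1$, $\delta$ or $R$. So $f^*\le\Phi$ for a suitable $C_1$.

\pt{Step 3:} Proof of (c).

Write $U_e:=U_{x_e,\lambda_e}$. After scaling, we need
\[
b_e\le2\bar h_e\ \text{ on }B(x_e,\lambda_e)\qquad\text{and}\qquad\int U_e^p|b_e-\bar h_e|\ud x\le\eta^2m_e\bar h_e .
\]
Let $B^*:=B(x_e,R^{1/2}\lambda_e)\subset B_e$. In case (II) we may assume that $\rho_e\le r_*$. For $x\in B^*$ and $e'\ne e$, we have $|x-x_{e'}|\ge R\lambda_{e'}$ and $Y_{e'}(x)=(1+\mathcal O(R^{-1/2}))Y_{e'}(x_e)$. Proposition~\ref{prop:end}(a), the bound \eqref{eq:diffuse} and $M\lesssim Y_e'$ now give
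\[
|b_e-\bar h_e|\le\big(\tfrac14\eta^2+C\delta+CR^{-1/2}\big)\bar h_e\le\tfrac12\eta^2\bar h_e\quad\text{on }B^*,
\]
for small $\delta$ and large $R$. Everywhere we have $b_e\lesssim\bar h_e+Y_e'+b_+\one_{\{|x-x_e|\ge r_*\}}$, where the last term is absent in case (I). For $r\ge1$,
\[
\int_{|y|>r}U^p\ud y\lesssim r^{-2\sigma},\qquad\int_{|y|>r}U(y)^p|y-y_0|^{-2\gamma}\ud y\lesssim r^{-2\sigma}|y_0|^{-2\gamma}.
\]
For the second bound, treat separately the region $|y-y_0|<|y_0|/2$. It contributes $\mathcal O(|y_0|^{-n})$, and only when $|y_0|>2r/3$. Consequently,
\[
\int_{\R^n\setminus B^*}U_e^p|b_e-\bar h_e|\ud x\lesssim m_e\big(R^{-\sigma}\bar h_e+(\lambda_e/r_*)^{2\sigma}b_+\big).
\]
In case (II) we have $\bar h_e\ge b_-$. So the integral is at most $\frac12\eta^2m_e\bar h_e$ when $R$ is large and, in case (II), $\|\nu\|$ is small. This proves (c).

\smallskip
For the last assertion, Proposition~\ref{prop:end}(b) and scaling give $w_e=I(F(b_e,w_e))$. We add these identities to $If=If^*$.
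\end{proof}

\section{Gluing technique}\label{sec:gluing}

\subsection{Infinitely many families}\label{sec:scheme}
Fix $A$ so large that every packing with at most two balls has $[\nu]\le A$, which is possible by Lemma~\ref{lm:basic}(c). Fix the constants of Proposition~\ref{prop:cluster}. We choose packings $\nu_0,\nu_1,\dots$ with $[\nu_k]\le A$ recursively, without solving any equation yet. Stage $k$ has a compact convex set $\mathcal X_k$ of states $(f,(z_e))$ and a function $W_k$. We write $u_k:=W_0+\dots+W_k$, and $\Sigma_k$ for the finite set of centers used up to stage $k$.

\pt{Stage $0$.} Take any packing $\nu_0$ with two balls, and define $W_0$ as in case (I). Choose $\epsilon_0>0$ with $\epsilon_0U\le\delta M$.

\pt{Stage $k\ge1$.} Let $K_k$ be any compact set of measure zero that is disjoint from $\Sigma_{k-1}$. If it is empty, put $W_k:=0$, $V_k:=\varnothing$, $\nu_k:=0$ and $\epsilon_k:=\epsilon_{k-1}$, and let $\mathcal X_k$ be a point.

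Otherwise, note that the positive function $u_{k-1}\in\mathcal C(\R^n\setminus\Sigma_{k-1})$ depends continuously on a state in the compact set $\mathcal X_0\times\dots\times\mathcal X_{k-1}$. On a fixed compact neighbourhood of $K_k$, these functions are therefore equicontinuous, and they satisfy $b_-\le u_{k-1}\le\frac12b_+$ with constants $b_\pm>0$. Let $V_k:=\{\dist(\cdot,K_k)<r_*\}$. Since $\sup I\one_{V_k}\lesssim|V_k|^{2\sigma/n}$, we can take $r_*$ so small that $V_k$ lies in this neighbourhood, \eqref{eq:smallV} holds, and, for all states,
\[
|u_{k-1}(x)-u_{k-1}(x')|\le\tfrac12\delta b_-\quad\text{whenever}\quad x\in K_k,\ |x-x'|<r_* .
\]
Put $\epsilon_k:=\min\{\epsilon_{k-1},\frac12\delta b_-\}$. Now let $\nu_k$ be \emph{any} packing centered on $K_k$ with $[\nu_k]\le A$ and $\|\nu_k\|\le\mathfrak m_k$. Define $W_k$ as in case (II), with $V=V_k$ and $\bar b_e:=u_{k-1}(x_e)$. The threshold $\mathfrak m_k\in(0,2^{-k}]$ is chosen before $\nu_k$. We take it so small that Proposition~\ref{prop:cluster} applies and that the bound $W_k\lesssim Y$ yields
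\begin{equation}\label{eq:tail}
W_k\le2^{-k}\epsilon_{k-1}U\quad\text{off }V_k .
\end{equation}

\begin{proposition}\label{prop:gluing}
For any such choices, there is a state in $\mathcal X:=\prod_k\mathcal X_k$ for which $u:=\sum_kW_k$ solves \eqref{eq:dual}. The singular set of $\uu=u/U$ is the closure of $\bigcup_k\Sigma_k$ in $\Sn$, and $u\ge c_AI\nu_k$ for all $k$.
\end{proposition}

\begin{proof}
For a state in $\mathcal X$, put
\[
S_k:=\sum_{j>k}\one_{\R^n\setminus V_j}W_j .
\]
By \eqref{eq:tail}, $S_k\le2^{-k}\epsilon_kU$. Let $b^0:=S_0$. For $k\ge1$, let $b^k:=u_{k-1}+S_k$ on $V_k$, and let $b^k$ be the constant $b_-$ of stage $k$ elsewhere. By the choice of $\epsilon_k$, each $b^k$ is a background for $\nu_k$ in the sense of Definition~\ref{def:setting}. So Proposition~\ref{prop:cluster} shows that the rule
\[
(f,(z_e))\longmapsto\big(f^*,(\mathscr T(\beta_e,\hat b_e,z_e))\big),
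\]
applied at all stages simultaneously, maps $\mathcal X$ into itself.

Consider a convergent sequence of states. Each $\beta_e$ converges to a positive number, and each $W_k$ converges pointwise away from its centers. By \eqref{eq:tail}, each $S_k$ converges pointwise. By dominated convergence, each $\hat b_e$ converges in $L^1_{\rm loc}$ and each $f^*$ converges in $L^2$. Hence our map is continuous. The set $\mathcal X$ is a compact, convex, metrizable subset of a locally convex space, so the Schauder--Tychonoff theorem gives a fixed point. At this point, $W_k=I(D(b^k,W_k))$ for every $k$.

Let $v_k:=u_k+S_k$. For $k\ge1$ we have $v_k=v_{k-1}+\one_{V_k}W_k$, and $v_{k-1}=b^k$ on $V_k$. Therefore
\[
D(b^0,W_0)=v_0^p,\qquad D(b^k,W_k)=v_k^p-v_{k-1}^p\quad(k\ge1).
\]
Summing gives $u_k=I(v_k^p)$. Both $u_k$ and $v_k$ increase to $u$, so $u=I(u^p)$ away from the centers.

The measure $\mu_\infty:=\sum_em_e\delta_{x_e}$, summed over all stages, is finite, and $u\lesssim I\mu_\infty$. Hence $\int U^pu\,\ud x\lesssim\int U\ud\mu_\infty<\infty$, and $\uu$ is locally bounded off the closure of $\bigcup\Sigma_k$ in $\Sn$. By Proposition~\ref{prop:end}(a), $u$ tends to infinity at every center. The lower bound is Proposition~\ref{prop:cluster}(a).
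\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Clearly (i) implies (ii). Assume (ii). Then $u=U\uu$ equals $I\mu$, where $\mu:=Q_{n,\sigma}^{-1}U^p\,P_{2\sigma}\uu\,\ud x$. This measure is finite, because $P_{2\sigma}\uu$ is integrable and is smooth near the pole of the projection. Since $(I\mu)^p\ud x\le\mu$, Lemma~\ref{lm:MV} gives $[\mu]\le C$. By Proposition~\ref{prop:necessary}, $\Wo\mu=\infty$ on $\Sigma$ and $\mu(\Sigma)=0$. The restrictions of $\mu$ to $\{\dist(\cdot,\Sigma)<1/k\}$ then satisfy \eqref{eq:thin}. This proves (iii).

Assume (iii). By Proposition~\ref{prop:thin}(a) and Lemma~\ref{lm:AH}(c), $\Sigma$ has measure zero. By Lemma~\ref{lm:packing}, there are constants $A$ and $c_1>0$ with the following property: every nonempty compact $K\subset\Sigma$ carries packings $\nu$ of arbitrarily small mass, with $[\nu]\le A$ and $\Wo\nu\ge c_1$ on $K$. We enlarge $A$ if necessary and run the scheme of Section~\ref{sec:scheme}, with $\nu_0$ centered at two points of $\Sigma$.

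Suppose that the stages before $k$ have been chosen. Their numbers $\beta_e$ are bounded below, uniformly in the state. By Proposition~\ref{prop:end}(a), there are $\kappa_k>0$ and $0<d_k\le1/k$ such that, for all states and all $x_e\in\Sigma_{k-1}$,
\begin{equation}\label{eq:oldend}
u_{k-1}(y)^{1/\gamma}\ge\kappa_k|y-x_e|^{-1}\quad\text{for}\quad|y-x_e|<2d_k .
\end{equation}
Put $r_k:=d_ke^{-2/\kappa_k}$ and $K_k:=\{x\in\Sigma:\dist(x,\Sigma_{k-1})\ge r_k\}$. If $K_k\ne\varnothing$, choose $\nu_k$ as above, with $\|\nu_k\|\le\mathfrak m_k$ and $k\|\nu_k\|^{1/\gamma}\le c_1/2$. Let $u$ be the solution given by Proposition~\ref{prop:gluing}. Its singular set is contained in $\Lambda$.

\pt{Claim:} There is $c_2>0$ such that every curve in $\R^n\setminus\Sigma$ that tends to a point $x\in\Sigma$ has length at least $c_2$.

For large $k$, the curve crosses all the spheres $\{|y-x|=r\}$ with $0<r<1/k$. Fix such a $k$. If $x\notin K_k$, then $|x-x_e|<r_k$ for some $x_e\in\Sigma_{k-1}$. By \eqref{eq:oldend}, the length is at least $\int_{r_k}^{d_k}\kappa_k(2r)^{-1}\ud r=1$. If $x\in K_k$, then $u(y)\ge c_AI\nu_k(y)\ge c_A(2r)^{-2\gamma}\nu_k(B(x,r))$ for $|y-x|=r$. So the length is at least
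\[
c_A\int_0^{1/k}\nu_k(B(x,r))^{1/\gamma}\frac{\ud r}{r^2}\ge c_A\big(\Wo\nu_k(x)-k\|\nu_k\|^{1/\gamma}\big)\ge\tfrac12c_Ac_1 .
\]
This proves the claim.

\smallskip
The claim applies to every tail of such a curve, so the curve has infinite length. Since $\uu$ is bounded below, a divergent curve in $\Sn\setminus\Lambda$ of finite length would have finite round length, and it would tend to a point of $\Lambda$. Hence the metric is complete. Proposition~\ref{prop:necessary} then shows that $\sing(\uu)=\Lambda$, and (i) holds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:capacity} and Corollary~\ref{cor:hausdorff}]
Lemma~\ref{lm:dual} excludes the case $\#\Lambda=1$. Theorem~\ref{thm:capacity} then follows from Theorem~\ref{thm:all} and Proposition~\ref{prop:thin}(a),(b). The corollary follows from Theorem~\ref{thm:all}, Proposition~\ref{prop:thin} and Lemma~\ref{lm:AH}(c).
\end{proof}

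\begin{proof}[Proof of Theorem~\ref{thm:weak}]
The empty set corresponds to $\uu=1$, and Lemma~\ref{lm:dual} excludes a single point. If $\#\Lambda\ge2$, take a finite or infinite sequence of distinct points $x_1,x_2,\dots$ that is dense in $\Lambda$, and project from a point outside this sequence. Center $\nu_0$ at $x_1$ and $x_2$. Let $K_k:=\{x_{k+2}\}$, or $K_k:=\varnothing$ once the sequence is exhausted, and let $\nu_k$ consist of one sufficiently small ball. Proposition~\ref{prop:gluing} gives the solution.
\end{proof}

\begin{remark}\label{rem:formulation}
{\rm For $\sigma=1$, Theorem~\ref{thm:capacity} remains true if the equation is imposed only on the domain $\Sn\setminus\Lambda$. Indeed, completeness gives $\dim_{\mathcal H}\Lambda\le\frac{n-2}2$ by \cite{SY}, so $\Sigma$ is polar. Then $u$ extends to a superharmonic function of the form $I\mu$ with $\mu$ finite, and Proposition~\ref{prop:necessary} and Lemma~\ref{lm:AH}(b) give \eqref{eq:cap}. A single point is excluded by \cite{CGS}.

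For higher orders, the equation across $\Lambda$ cannot be dropped from the necessity statement. If $\sigma=2$ and $n\ge5$, a multiple of $(x_1^2+x_2^2)^{-\gamma/2}$ solves $\Delta^2u=u^p$ off $\R^{n-2}$. It defines a complete metric, although $n-2>\gamma$.}
\end{remark}

\appendix

\section{Thin sets, capacity and Hausdorff measure}\label{sec:thin}

The exponents in \eqref{eq:cap} satisfy $q-1=\gamma$ and $n-\alpha q=\gamma$. The Wolff potential attached to $\Capa_{\alpha,q}$ is therefore
\[
\Wo_1\mu(x):=\int_0^1\mu(B(x,r))^{1/\gamma}r^{-2}\ud r,\qquad\text{and}\qquad0\le\Wo\mu-\Wo_1\mu\le\|\mu\|^{1/\gamma}.
\]
We quote the following facts from \cite[Sections~4.5, 6.3 and 5.1]{AH}.

\begin{lemmaletter}\label{lm:AH}
Let $\Sigma\subset\R^n$ be compact.
\begin{itemize}
\item[{\rm(a)}] If $\Sigma$ carries a probability measure $\mu$ with $\int\Wo_1\mu\,\ud\mu<\infty$, then $\Capa_{\alpha,q}(\Sigma)>0$.
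\item[{\rm(b)}] For every finite measure $\mu$ and every $t>0$, $\Capa_{\alpha,q}(\{\Wo_1\mu>t\})\lesssim t^{-\gamma}\|\mu\|$.
\item[{\rm(c)}] If $\mathcal H^\gamma(\Sigma)<\infty$, then $\Capa_{\alpha,q}(\Sigma)=0$. If $\Capa_{\alpha,q}(\Sigma)=0$, then $\dim_{\mathcal H}\Sigma\le\gamma$.
\end{itemize}
\end{lemmaletter}

\begin{proposition}\label{prop:thin}
Let $\Sigma\subset\R^n$ be compact and nonempty.
\begin{itemize}
\item[{\rm(a)}] If $\Sigma$ is $\sigma$-thin, then $\Capa_{\alpha,q}(\Sigma)=0$.
\item[{\rm(b)}] If $\sigma\ge\frac12$ and $\Capa_{\alpha,q}(\Sigma)=0$, then $\Sigma$ is $\sigma$-thin.
\item[{\rm(c)}] If $\dim_{\mathcal H}\Sigma<\gamma$, then $\Sigma$ is $\sigma$-thin.
\item[{\rm(d)}] If $\sigma<\frac12$ and $\Sigma$ is $\sigma$-thin, then $\mathcal H^\gamma(\Sigma)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) follows from Lemma~\ref{lm:AH}(b) with $t=\frac12$. In (b) and (c) it is enough to obtain $\Wo\mu_k\ge c$ on $\Sigma$, since we may multiply the measures by a constant.

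\pt{Proof of (b).}
Fix $J$, and call the dyadic cubes of side $2^{-J}$ that meet $\Sigma$ leaves. Consider the probability measures that are carried by the leaves and are uniform on each of them. They form a finite-dimensional simplex, on which we minimize
\[
\int\Wo^J\mu\,\ud\mu=\sum_{\ell(Q)\ge2^{-J}}\frac{\mu(Q)^{1+1/\gamma}}{\ell(Q)},\qquad\text{where}\quad\Wo^J\mu:=\sum_{\ell(Q)\ge2^{-J}}\theta_Q(\mu)^{1/\gamma}\one_Q .
\]
Let $\mu$ be a minimizer and $E_J$ the minimum. The first variation gives $\Wo^J\mu\ge E_J$ on every leaf, with equality on the leaves of positive mass. Inside a leaf, $\theta_Q(\mu)$ decreases geometrically with $\ell(Q)$. Hence
\begin{equation}\label{eq:equilibrium}
\sum_{Q\ni x}\theta_Q(\mu)^{1/\gamma}\lesssim E_J\quad\text{for $\mu$-a.e. }x,
\end{equation}
where the sum is over all dyadic cubes. It follows that
\[
\int\Wo\mu\,\ud\mu\lesssim\sum_Q\ell(Q)^{-1}\mu(3Q)^{1+1/\gamma}\lesssim\sum_Q\ell(Q)^{-1}\mu(Q)^{1+1/\gamma}\lesssim E_J .
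\]
The left side is lower semicontinuous under weak convergence. If $E_J$ were bounded along a subsequence, a weak limit of the minimizers would contradict Lemma~\ref{lm:AH}(a). So $E_J\to\infty$.

The measures $\mu_J:=E_J^{-\gamma}\mu$ have mass tending to zero, and $\Wo\mu_J\gtrsim\Wo^J\mu_J\ge1$ on $\Sigma$. Since $p-1=2\sigma/\gamma$ and $2\sigma\ge1$, \eqref{eq:equilibrium} gives
\[
\sum_{Q\ni x}\theta_Q(\mu_J)^{p-1}\le\Big(\sum_{Q\ni x}\theta_Q(\mu_J)^{1/\gamma}\Big)^{2\sigma}\lesssim1\quad\text{for $\mu_J$-a.e. }x.
\]
Lemma~\ref{lm:basic}(a), applied to the restrictions of $\mu_J$, yields $[\mu_J]\lesssim1$.

\pt{Proof of (c).}
Fix $s$ with $\dim_{\mathcal H}\Sigma<s<\gamma$, and let $0<\epsilon<1$. Cover $\Sigma$ by finitely many disjoint dyadic cubes $Q_i$, of sides $\ell_i$, with $\sum\ell_i^s<\epsilon$. Whenever a dyadic cube $Q$ has $\sum_{Q_i\subset Q}\ell_i^s>\ell(Q)^s$, replace these cubes by $Q$. This lowers both the sum and the number of cubes. After finitely many steps, $\sum_{Q_i\subset Q}\ell_i^s\le\ell(Q)^s$ for every $Q$.

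Let $\mu$ be uniform of mass $\ell_i^\gamma$ on each $Q_i$. Then $\|\mu\|<\epsilon$ and $\Wo\mu\ge c$ on $\Sigma$. Let $E$ be a Borel set. If $Q$ is not strictly contained in any $Q_i$, H\"older's inequality with the weights $\ell_i^s$ gives
\[
\frac{\mu_E(Q)^p}{\ell(Q)^{\gamma(p-1)}}\le\sum_{Q_i\subset Q}\mu_E(Q_i)\Big(\frac{\ell_i}{\ell(Q)}\Big)^{(\gamma-s)(p-1)} .
\]
If $Q\subsetneq Q_i$, the left side is at most $\mu_E(Q)(\ell(Q)/\ell_i)^{(n-\gamma)(p-1)}$. Summing over $Q$ and using Lemma~\ref{lm:basic}(a), we bound $[\mu]$ by a constant that depends only on $n$, $\sigma$ and $s$.

\pt{Proof of (d).}
Suppose that $\mathcal H^\gamma(\Sigma)>0$. By Frostman's lemma, $\Sigma$ carries a finite measure $\nu\ne0$ with $\nu(Q)\le\ell(Q)^\gamma$ for all cubes $Q$. Let $[\mu]\le A$ and $\Wo\mu\ge1$ on $\Sigma$. Write $1/\gamma=(p-1)+\kappa$, where $\kappa=(1-2\sigma)/\gamma\in(0,1)$.

Fix a dyadic grid. For $t\in2^{\mathbb Z}$, let $\mathcal D_t$ consist of its cubes with $\ell(Q)\le1$ and $t\nu(Q)<\mu(Q)\le2t\nu(Q)$. These cubes have $\theta_Q(\mu)\le2t$. The maximal ones are disjoint, so their total $\mu$-mass is at most $\min\{2t\|\nu\|,\|\mu\|\}$. We apply Lemma~\ref{lm:basic}(a) to the restriction of $\mu$ to each maximal cube and find
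\[
\sum_{Q\in\mathcal D_t}\theta_Q(\mu)^{1/\gamma}\nu(Q)\lesssim t^{\kappa-1}\sum_{Q\in\mathcal D_t}\theta_Q(\mu)^{p-1}\mu(Q)\lesssim At^{\kappa-1}\min\{t\|\nu\|,\|\mu\|\}.
\]
The sum over $t$ is $\mathcal O(A\|\mu\|^\kappa\|\nu\|^{1-\kappa})$. There are finitely many shifted dyadic grids such that every ball lies in a cube of comparable size from one of them. Adding the estimates for these grids, we obtain
\[
\|\nu\|\le\int\Wo\mu\,\ud\nu\lesssim A\|\mu\|^\kappa\|\nu\|^{1-\kappa}+\|\mu\|^{1/\gamma}\|\nu\| .
\]
Thus $\|\mu\|$ is bounded below in terms of $A$ and $\nu$, and $\Sigma$ is not $\sigma$-thin.
\end{proof}

\end{document}
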